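# Metastability for the long-range Ising model at fixed subcritical temperature under Glauber dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the Ising ferromagnet on $\mathbb Z^d$, $d\ge1$, with couplings decaying like $|x|^{-d-s}$, $0<s<1$. The temperature is fixed anywhere below the critical one, all spins are initially minus, and the external field $h>0$ tends to zero. We prove that the plus phase replaces the minus phase at time
$$\exp\Big\{\Big(\frac{\Gamma}{d+1}+o(1)\Big)h^{-(d-s)/s}\Big\},$$
where $\Gamma$ is an explicit function of the spontaneous magnetization. We also determine the exponent in finite boxes, and show that the critical droplet is a Euclidean ball. This gives, for these models and in every dimension, the analogue of the Schonmann–Shlosman theorem for the planar nearest-neighbour model.

## 1 Introduction

A ferromagnet magnetized against a weak field keeps its magnetization for a very long time and then reverses it abruptly. The reversal starts when a thermal fluctuation creates a droplet of the stable phase that is large enough to grow. A theory of this *metastable* behaviour should say how long the system waits, which *critical configurations* it crosses, and how the new phase spreads.

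We address these questions for the Ising model with couplings of order $|x|^{-d-s}$, $0<s<1$. In this range a droplet of diameter $r$ has boundary energy of order $r^{d-s}$, rather than $r^{d-1}$. To our knowledge, the relaxation time was not known at fixed temperature in any dimension. Our goal is to find its logarithmic asymptotics, with the exact constant, in all dimensions and at all subcritical temperatures.

Our starting point is the energy landscape analysis that Bet, Gallo and Nardi [4] carry out for the Potts model as $\beta\to\infty$, in the tradition of [2, 22]. It has three parts.

1. Every path to the stable phase crosses the configurations with a given number of flipped spins, and an isoperimetric inequality bounds their energy from below.
2. A reference path of nested optimal droplets attains this bound.
3. Deep traps are excluded by bounding the cost of expanding the stable phase from a given configuration.

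At fixed temperature the energy of a single configuration no longer controls the dynamics. We therefore apply the three steps to the free energy of coarse-grained profiles, which turns out to be a fractional perimeter minus a volume.

The return from profiles to spins rests on one feature of the range $s<1$: the interaction across a regular surface is, to leading order, a continuous function of the profile. Configurations can thus be cut and pasted at a known cost. This replaces the spatial mixing estimates used for short-range models.

**Literature on the long-range Ising model.** Dyson [13] proved the phase transition in dimension one, where phase separation at low temperature was studied in [8]. The relation between ground states and fractional perimeters is developed in [10]. Van Enter, Kimura, Ruszel and Spitoni [14] analysed nucleation on a finite interval, with $h$ fixed and $\beta\to\infty$. Theirs is the closest rigorous work on these dynamics; see also the survey [18]. The scaling of critical droplets in long-range chains is discussed from the physical side in [1].

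**Literature on metastability.** The pathwise approach originates in [7], and the potential-theoretic approach is presented in [6]. For the nearest-neighbour model in infinite volume, the limit $\beta\to\infty$ is treated in [11, 9]. At fixed temperature and $h\to0$, Schonmann [27] found the order of the logarithm of the relaxation time at low temperature. Schonmann and Shlosman [28] found the exact constant for $d=2$ at all subcritical temperatures, and upper bounds for dilute models appear in [5]. From these works we take the space-time cone that produces the factor $1/(d+1)$, and the use of restricted ensembles. Other borrowed tools are credited where they appear.

**Outline.** Section 2 defines the model and Section 3 states the results. Section 4 identifies the free energy landscape. Section 5 treats nucleation and relaxation in the stable phase, and Section 6 the bottleneck. Section 7 proves the results on the relaxation time and the gate.

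## 2 Model description

Let $J(0)=0$ and $J(x)=J(-x)>0$ for $x\in\mathbb Z^d\setminus\{0\}$. For a finite set $\Lambda$, a field $b\in\mathbb R^\Lambda$ and $\sigma\in\{-1,+1\}^\Lambda$, put
$$H^b_\Lambda(\sigma)=-\sum_{\{x,y\}\subset\Lambda}J(x-y)\sigma_x\sigma_y-\sum_{x\in\Lambda}b_x\sigma_x,\qquad \mu_\Lambda^b\propto e^{-\beta H_\Lambda^b}.$$
The free zero-field measure is $\mu^0_\Lambda$. Minus boundary conditions add $-\sum_{y\notin\Lambda}J(x-y)$ to $b_x$. Let $\mu^\pm$ be the plus and minus states at zero field, $m=m(\beta)=\mu^+(\sigma_0)$, and $\beta_c=\inf\{\beta:m(\beta)>0\}$.

The dynamics is the heat bath. Each site has a rate-one Poisson clock, and each ring carries an independent uniform variable $U$. When $x$ rings, its spin becomes $+1$ if
$$U\le\tfrac12+\tfrac12\tanh\Big(\beta\sum_yJ(x-y)\sigma_y+\beta b_x\Big),$$
and $-1$ otherwise. With common clocks and marks, the process is increasing in the initial condition, the field and the boundary condition.

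We write $\sigma^L_t$ for the process in $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$ with field $h$ and minus boundary conditions, started from the all-minus configuration $\boxminus$. Its increasing limit $\sigma_t^\infty$ is the infinite-volume dynamics [20].

Flip rates are bounded below. Hence the Dirichlet form $\mathcal E(f)$ is at least $c\sum_{x,\sigma}\mu(\sigma)(f(\sigma^x)-f(\sigma))^2$, where $\sigma^x$ is $\sigma$ flipped at $x$. If an event $\mathcal C$ depends on $n$ spins, counting the rings at these sites shows that a stationary heat bath with law $\mu$ satisfies
$$\mathbb P(\text{the process visits }\mathcal C\text{ by time }t)\le(1+nt)\,\mu(\mathcal C).\tag{2.1}$$

**Profiles.** The scales of length and free energy are
$$N=h^{-1/s},\qquad a=N^{d-s}=h^{-(d-s)/s}.$$
Unless otherwise stated, limits are taken as $h\to0$. For a cube $D=[-\rho,\rho]^d$, let $\Lambda=ND\cap\mathbb Z^d$. The *profile* of $\sigma$ is the function $u_\sigma(y)=\sigma_{\lfloor Ny\rfloor}$ on $D$, set to zero where this is undefined. It belongs to $\mathcal U=\{u\in L^\infty(D):|u|\le1\}$. The norm
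$$\|u\|_*=\sup\Big\{\Big|\int_Qu\Big|:\ Q\subset D\text{ an axis-parallel box}\Big\}$$
metrizes the weak-$*$ topology of $\mathcal U$, which is compact. A droplet $E\subset D$ has profile $u_E=m(2\mathbb 1_E-1)$. We identify sets of profiles with the corresponding sets of configurations.

Let $k(z)=|z|^{-d-s}$, and define
$$\mathcal K(E,E')=\int_E\int_{E'}k(x-y)\,dy\,dx,\qquad k_D(x)=\int_{\mathbb R^d\setminus D}k(x-y)\,dy,$$
$$\operatorname{Per}(E)=\mathcal K(E,\mathbb R^d\setminus E),\qquad \operatorname{Per}_D(E)=\mathcal K(E,D\setminus E).$$
Then $\operatorname{Per}(E)=\operatorname{Per}_D(E)+\int_Ek_D$ for $E\subset D$. The perimeter is submodular:
$$\operatorname{Per}(E\cup E')+\operatorname{Per}(E\cap E')\le\operatorname{Per}(E)+\operatorname{Per}(E').\tag{2.2}$$
Let $c_{d,s}$ be the perimeter of a ball of unit volume, and $B_r$ the ball of radius $r$ about the origin.

**Results from the literature.** We use the following four facts.

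**(K1)** [15, 16] If $0<|E|<\infty$, then
$$\operatorname{Per}(E)\ge c_{d,s}|E|^{1-s/d}\big(1+c\,\alpha(E)^{4/s}\big).$$
Here $c=c(d,s)>0$, and $\alpha(E)$ is the minimum of $|E\triangle B|/|E|$ over balls $B$ of volume $|E|$.

**(K2)** [25] For summable, irreducible, translation-invariant ferromagnetic couplings, every translation-invariant zero-field Gibbs state is a mixture of $\mu^+$ and $\mu^-$. Moreover $m(\beta)$ is continuous for $\beta>\beta_c$.

**(K3)** [17, Chapters 1 and 3] The measure $\mu^0_\Lambda$ is obtained by giving independent fair signs to the clusters of the free random-cluster measure $\phi_\Lambda$. Given all other edges, $\{x,y\}$ is open with probability at least $\tanh(\beta J(x-y))$. The restriction of $\phi_\Lambda$ to disjoint subgraphs dominates the product of their free measures.

**(K4)** [23] Let a ferromagnetic heat bath with invariant law $\mu$ start from a law $\nu$ such that $\nu/\mu$ is decreasing. Suppressing updates according to a deterministic schedule makes the law at any later time stochastically smaller.

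## 3 Main results

**Assumption 3.1.** We have $d\ge1$, $0<s<1$, $|x|^{d+s}J(x)\to1$ as $|x|\to\infty$, and $\beta>\beta_c$ is fixed.

### 3.1 Free energy landscape

For a field profile $g$, define the free energy of a droplet by
$$\mathcal F_g(E)=2\beta m\Big(m\operatorname{Per}(E)-\int_Eg\Big),\qquad\mathcal F=\mathcal F_1.$$
A ball of volume $v$ has $\mathcal F$ equal to $F(v)=2\beta m(mc_{d,s}v^{1-s/d}-v)$. This concave function attains its maximum $\Gamma$ at $v_c$, where
$$v_c=\Big(\frac{d-s}{d}\,m\,c_{d,s}\Big)^{d/s},\qquad\Gamma=\frac{2\beta ms}{d-s}\,v_c.\tag{3.1}$$

**Theorem 3.1** (Free energy of a profile). *Let $\theta$ be bounded and Riemann integrable on $D$. Let $\mu$ be the Gibbs measure in $\Lambda$ with minus boundary conditions and field $h\theta(x/N)$, and put $g=\theta-(1-m)k_D$. Then $u_\sigma$ satisfies a large deviation principle with speed $a$ and rate*
$$I(u_E)=\mathcal F_g(E)-\min_{E'\subset D}\mathcal F_g(E'),$$
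*with $I=\infty$ on profiles not of the form $u_E$.*

The proof is in Subsection 4.3.

**Proposition 3.2** (Free energy barrier). *Along every $L^1$-continuous family of sets from $\varnothing$ to a set of volume at least $v_c$, the supremum of $\mathcal F$ is at least $\Gamma$. Equality holds for growing concentric balls.*

*Proof.* Some member of the family has volume $v_c$, and (K1) applies to it. Along balls, $\mathcal F=F\le\Gamma$. ∎

### 3.2 Asymptotic behaviour of the relaxation time

**Theorem 3.3** (Relaxation time). *Let $L=L(h)\in\mathbb N\cup\{\infty\}$ satisfy $L/N\to\infty$ and $a^{-1}\log L\to\ell\in[0,\infty]$. Put*
$$\kappa(\ell)=\max\Big\{\Gamma-d\ell,\ \frac{\Gamma}{d+1}\Big\}.$$
*Fix $\lambda>0$ and let $t=e^{\lambda a}$. For every function $f$ of finitely many spins:*

*(a) if $\lambda<\kappa(\ell)$, then $\mathbb Ef(\sigma^L_t)\to\mu^-(f)$;*

*(b) if $\lambda>\kappa(\ell)$, then $\mathbb Ef(\sigma^L_t)\to\mu^+(f)$.*

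*In particular, the threshold on $\mathbb Z^d$ is $\Gamma/(d+1)$.*

For example, in dimension one $c_{1,s}=2/(s(1-s))$. The Dyson model therefore relaxes at time
$$\exp\Big\{(1+o(1))\,\frac{\beta ms}{1-s}\Big(\frac{2m}{s}\Big)^{1/s}h^{-(1-s)/s}\Big\}.$$

### 3.3 Gate for the metastable transition

Consider the process in $\Lambda=ND\cap\mathbb Z^d$ with field $h$ and minus boundary conditions. Define the volume of the plus phase and its hitting time by
$$v(\sigma)=N^{-d}\sum_{x\in\Lambda}\frac{\sigma_x+m}{2m},\qquad\tau=\inf\{t:v(\sigma_t)\ge v_c\}.$$

**Theorem 3.4** (Critical droplet). *Start the process from its Gibbs measure conditioned on $\{v<v_c\}$. For every $\varepsilon>0$ and all $\rho\ge\rho_0(\varepsilon)$, the following hold with probability tending to one:*

*(a) $e^{(\Gamma-\varepsilon)a}<\tau<e^{(\Gamma+\varepsilon)a}$;*

*(b) $\|u_{\sigma_\tau}-u_{B\cap D}\|_*<\varepsilon$ for some ball $B$ of volume $v_c$.*

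Both theorems are proved in Section 7.

**Remark 3.5.** The short-distance couplings enter the results only through $m$. We do not treat $s\ge1$, where Lemma 4.1 fails, and we do not compute subexponential prefactors.

## 4 Free energy landscape analysis

In Sections 4 and 5 the constants $c,C$ may depend on $D$.

### 4.1 Interaction across a regular boundary

Call $A\subset D$ *$C_0$-regular* if, for $r\le1$, the $r$-neighbourhood of $\partial A$ has volume at most $C_0r$. Put $A_N=NA\cap\mathbb Z^d$ and
$$Q_A(u,u')=\int_A\int_{D\setminus A}k(x-y)u(x)u'(y)\,dy\,dx.$$

**Lemma 4.1.** *The following hold uniformly over $C_0$-regular sets $A$.*

*(a) The pairs $x\in A_N$, $y\in\Lambda\setminus A_N$ with $|x-y|\le rN$ have total coupling at most $Cr^{1-s}a$.*

*(b) Uniformly in $\sigma,\sigma'\in[-1,1]^\Lambda$,*
$$a^{-1}\sum_{x\in A_N,\ y\in\Lambda\setminus A_N}J(x-y)\sigma_x\sigma'_y=Q_A(u_\sigma,u_{\sigma'})+o(1).$$

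*(c) The functions $Q_A$ are equicontinuous on $\mathcal U^2$.*

*Proof.* At most $CN^{d-1}|z|$ of the pairs have difference $z$, and $\sum_{|z|\le rN}|z|J(z)\le C(rN)^{1-s}$. This gives (a), and the same bound holds for the integral. We may therefore cut off the kernel smoothly near the diagonal, with error $O(r^{1-s})$. What remains is a Riemann sum, which gives (b).

For (c), approximate the cut-off kernel uniformly by a function that is constant on products of small cubes. Approximate $A$ in measure by a union of such cubes. The resulting expression is a polynomial in finitely many integrals over boxes. ∎

### 4.2 Random-cluster estimates

**Lemma 4.2.** *For each $\delta>0$ there is $c>0$ with the following property, for all large lattice cubes $\Delta$ and all $T\ge1$. The $\phi_\Delta$-probability that clusters of at least $T$ sites cover more than $(m+\delta)|\Delta|$ sites is at most $2^{1+|\Delta|/T}e^{-c|\Delta|}$.*

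*Proof.* Given this event, with probability at least $2^{-1-|\Delta|/T}$ all large clusters receive the sign plus and the remaining spins have nonnegative sum. The mean spin then exceeds $m+\delta$. The right derivative of the pressure at zero field is $\beta m$. By Chernoff's bound, such a mean spin has probability at most $e^{-c|\Delta|}$. ∎

The next proof follows the cluster-merging idea of Berger [3].

**Lemma 4.3.** *Under $\phi_\Delta$, the density of the largest cluster tends to $m$ in probability as the side $K$ of the cube $\Delta$ tends to infinity.*

*Proof.* By Lemma 4.2 with $T=K^{d/2}$, it suffices to show that the expected density has lower limit at least $m$.

Fix $\delta>0$. By (K2), choose $\beta'\in(\beta_c,\beta)$ with $m':=m(\beta')>m-\delta$. Split each edge into two parallel edges with strengths $\beta'J$ and $(\beta-\beta')J$. By (K3), the configuration contains a union $\omega'\cup\omega''$ of independent configurations. Here $\omega'$ has the free law at $\beta'$, and $\omega''$ has independent edges with probabilities $\tanh((\beta-\beta')J)$.

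**Step 1: a fixed scale.** Let $b$ be a cube of side $K_0$, inside a much larger concentric cube $b^+$. Under the free measure at $\beta'$ in $b^+$, let $c_i$ be the densities in $b$ of the clusters, and let $M$ be the mean spin in $b$. Averaging over the signs gives
$$\mathbb E(M^2-m'^2)^2=\mathbb E\Big(\sum c_i^2-m'^2\Big)^2+2\,\mathbb E\Big[\Big(\sum c_i^2\Big)^2-\sum c_i^4\Big].$$
By (K2) and the ergodicity of the plus and minus states, the left side tends to zero as $b^+\uparrow\mathbb Z^d$ and then $K_0\to\infty$. Both terms on the right are nonnegative, and $\max c_i^2\ge\sum c_i^4/\sum c_i^2$. Hence $\mathbb E\max c_i\ge m-2\delta$ for large $K_0$ and a suitable $b^+$.

**Step 2: merging.** Enclose $\Delta$ in a cube of side $2^jK_0<2K$, and subdivide this cube dyadically down to side $K_0$. For a smallest cube $b$ with $b^+\subset\Delta$, let $G_b$ be the largest intersection of $b$ with an $\omega'$-cluster. For the other smallest cubes, let $G_b=\varnothing$.

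Put $\zeta=(d-s)/4$. In a cube of side $2l$, retain those children whose sets have at least $l^{d-\zeta}$ sites. If every two retained sets are joined by an $\omega''$-edge, assign their union to the parent. Otherwise assign $\varnothing$.

The edges inspected here were not inspected at lower levels. The conditional probability of failure is therefore at most $4^d\exp(-c'l^{(d-s)/2})$, with $c'$ independent of $K_0$. So the expected loss of density at this level is at most
$$l^{-\zeta}+4^d\exp(-c'l^{(d-s)/2}).$$
For large $K_0$, the sum of these losses over $l=2^iK_0$ is less than $2^{-d}\delta$. The final set lies in one cluster and has expected size at least $(m-3\delta-o(1))K^d$. ∎

### 4.3 Free energy landscape: proof of the main result

**Proposition 4.4.** *Under $\mu_\Lambda^0$, the profile satisfies a large deviation principle with speed $a$. The rate is $I_0(u_E)=2\beta m^2\operatorname{Per}_D(E)$, and $I_0=\infty$ on other profiles.*

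*Proof.* Define
$$\underline I(u)=\lim_{r\downarrow0}\liminf_{h\to0}\big(-a^{-1}\log\mu^0_\Lambda(\|u_\sigma-u\|_*<r)\big),$$
and define $\overline I$ in the same way with $\limsup$. Both functions are lower semicontinuous. Since $\mathcal U$ is compact, it suffices to prove $\underline I=\overline I=I_0$ [12, Theorem 4.1.11].

**Step 1: finite rate forces $u=u_E$ with $\operatorname{Per}_D(E)<\infty$.** We coarse-grain in the manner of [24]. Call an event *negligible* if its probability is at most $e^{-Ma}$ for every fixed $M$ and all small $h$.

Fix $\delta<m/2$. Cover all but $o(N^d)$ sites of $\Lambda$ by disjoint blocks of side $K=\lceil N^{s/d}\rceil=o(N)$. Their number $n$ is of order $a$. A block is *good* if its internal edges connect $\lceil(m-\delta)K^d\rceil$ sites. In each good block choose such a set of sites, its *core*, by a rule depending only on the internal edges.

The following three events are negligible.

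- More than $\delta n$ blocks are bad. By (K3) and Lemma 4.3, the probability is at most $2^nq^{\delta n}$ with $q\to0$.
- Clusters of at least $T=N^{s/2}$ sites cover more than $(m+\delta)|\Lambda|$ sites. This is Lemma 4.2.
- In some lattice box, the spins in clusters of fewer than $T$ sites have a sum exceeding $\delta N^d$ in modulus. By Hoeffding's inequality, the probability is at most $N^Ce^{-cN^d/T}$.

Every core lies in a cluster of at least $T$ sites. Outside the three events, the cores therefore account for all but $C\delta N^d$ sites of these clusters. Let $w^\pm$ be the rescaled indicator of the blocks whose core has spin $\pm$. Then
$$\|u_\sigma-m(w^+-w^-)\|_*\le C\delta,\qquad\|1-w^+-w^-\|_{L^1}\le C\delta.\tag{4.1}$$

A given pattern $(w^+,w^-)$ requires all edges between plus cores and minus cores to be closed. Condition on the internal edges and apply (K3). For every fixed $r>0$ and small $h$, the pattern has probability at most $e^{-caS_r}$, where
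$$S_r=\iint w^+(x)w^-(y)(|x-y|+r)^{-d-s}\,dx\,dy$$
and $c$ does not depend on $\delta$ or $r$. There are at most $3^n\le e^{Ca}$ patterns.

Suppose $\underline I(u)<\infty$. For all $\delta$ and $r$, some pattern then satisfies (4.1) with $u$ in place of $u_\sigma$, together with $S_r\le C(\underline I(u)+1)$. Let $\delta\to0$, and then $r\to0$. We obtain $u=m(2w-1)$ with $0\le w\le1$ and
$$\iint w(x)(1-w(y))k(x-y)\,dx\,dy<\infty.$$
Now $w(x)(1-w(y))+w(y)(1-w(x))\ge\min\{w(x),1-w(x)\}$, while $\int_Dk(x-y)\,dy=\infty$. Hence $w$ is an indicator function, and the claim follows.

**Step 2: approximation by unions of cubes.** Let $\operatorname{Per}_D(E)<\infty$. Divide $D$ into $j^d$ equal cubes of side $l$. Form $E_j$ by including each cube $Q$ independently with probability $|E\cap Q|/|Q|$. Then $\mathbb E|E_j\triangle E|\to0$, and
$$\mathbb E\operatorname{Per}_D(E_j)=\sum_{Q\ne Q'}\frac{|E\cap Q|\,|Q'\setminus E|}{l^{2d}}\,\mathcal K(Q,Q').$$
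If $Q$ and $Q'$ are at distance at least $Ml$, the summand is at most $(1+C/M)\mathcal K(E\cap Q,Q'\setminus E)$. Otherwise it is at most $C_M\mathcal K(E\cap Q,Q'\setminus E)$, because $\mathcal K(Q,Q')\le Cl^{d-s}$. The sum of the latter terms tends to zero by dominated convergence.

We can thus choose a deterministic subsequence with $\mathbb 1_{E_j}\to\mathbb 1_E$ almost everywhere and $\limsup\operatorname{Per}_D(E_j)\le\operatorname{Per}_D(E)$. By the lemmas of Fatou and Scheffé,
$$k(x-y)\mathbb 1_{E_j}(x)\mathbb 1_{D\setminus E_j}(y)\longrightarrow k(x-y)\mathbb 1_E(x)\mathbb 1_{D\setminus E}(y)\quad\text{in }L^1(D^2).\tag{4.2}$$

**Step 3: the exact constant.** Let $A$ be regular and put $u^A=u(1-2\mathbb 1_A)$. Flipping the spins in $A_N$ is a bijection. By Lemma 4.1 it changes the energy by $2aQ_A(u_\sigma,u_\sigma)+o(a)$. Hence
$$\underline I(u)=\underline I(u^A)-2\beta Q_A(u,u),\tag{4.3}$$
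and the same identity holds for $\overline I$.

Take $u=u_E$ and $A=E_j$. Since $\underline I\ge0$, (4.2) gives $\underline I(u_E)\ge I_0(u_E)$. With Step 1, this proves $\underline I\ge I_0$ everywhere.

The function $I_0$ vanishes only at the constant profiles $\pm m$. By compactness and spin symmetry, every small neighbourhood of $-m$ has probability tending to $1/2$. Thus $\overline I(-m)=0$, and (4.3) gives $\overline I(u_{E_j})=I_0(u_{E_j})$. Lower semicontinuity and (4.2) yield $\overline I(u_E)\le I_0(u_E)$. ∎

Varadhan's lemma [12, Theorem 4.3.1] now gives the following.

**Corollary 4.5.** *Suppose $\sup_\sigma|G_N(\sigma)-G(u_\sigma)|\to0$ along a sequence of values of $N$, with $G$ continuous on $\mathcal U$. Then the probability measures proportional to $e^{-aG_N}\mu_\Lambda^0$ satisfy a large deviation principle with rate $I_0+G-\min(I_0+G)$.*

*Proof of Theorem 3.1.* The total field, multiplied by $N^s$, converges to $\theta-k_D$ in $L^1(D)$. Here the boundary term is dominated by $C\operatorname{dist}(\cdot,\partial D)^{-s}$, which is integrable. Apply Corollary 4.5 with $G(u)=-\beta\int u(\theta-k_D)$. Up to a constant, the rate at $u_E$ is
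$$2\beta m^2\operatorname{Per}_D(E)-2\beta m\int_E(\theta-k_D)=\mathcal F_g(E).\qquad∎$$

## 5 Nucleation and relaxation in the stable phase

Fix $\gamma\in(1/2,1)$ and $\eta>0$. We compare the process with one in a weaker field, chosen so that the stable profile is a ball.

Given $R$, take any $\rho$ so large that $B_R$ lies in the interior of $D$ and $(1-m)k_D\le1-\gamma$ on $B_R$. Put
$$\theta=\gamma+(1-m)k_D\ \text{ on }B_R,\qquad\theta=-1\ \text{ on }D\setminus B_R.$$
Then $\theta\le1$, while $g=\gamma$ on $B_R$ and $g\le-1$ elsewhere. In this section $\mu$, $g$ and $I$ are those of Theorem 3.1 for this $\theta$, and $P_t$ is the corresponding semigroup.

The concave function $F_\gamma(v)=2\beta m(mc_{d,s}v^{1-s/d}-\gamma v)$ has maximum $\Gamma_\gamma=\gamma^{1-d/s}\Gamma$, attained at $v_\gamma=\gamma^{-d/s}v_c$. By (K1),
$$\mathcal F_g(E)\ge F_\gamma(|E\cap B_R|)+2\beta m|E\setminus B_R|,\tag{5.1}$$
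with equality for balls contained in $B_R$.

### 5.1 Estimate on the stability level

The next lemma plays the role of the stability level estimates of [4]. Taking unions with a reference path is a classical use of submodularity; see [6, Chapter 17].

**Lemma 5.1.** *Let $R$ be sufficiently large in terms of $\gamma$ and $\eta$. Then $|B_R|>2v_\gamma$, and $u_{B_R}$ is the only zero of $I$. Moreover, every $E$ with $I(u_E)\le2\Gamma$ is joined to $B_R$ by an $L^1$-continuous path of subsets of $D$ on which $\mathcal F_g\le\mathcal F_g(E)+\eta$.*

*Proof.* Let $V=|B_R|$ be so large that $F_\gamma(V)\le-\beta m\gamma V$. By concavity, $F_\gamma(v)\ge vF_\gamma(V)/V$ on $[0,V]$. With (5.1), this gives
$$\mathcal F_g(E)-\mathcal F_g(B_R)\ge\beta m\gamma\,|E\triangle B_R|.$$
So $B_R$ is the unique minimizer. Also, $I(u_E)\le2\Gamma$ bounds $|B_R\setminus E|$ independently of $R$ and $D$.

Choose $\delta<v_\gamma$ so that $|F_\gamma(v)-F_\gamma(v')|\le\eta$ whenever $v,v'\le2v_\gamma$ and $|v-v'|\le\delta$. For large $R$, the ball $B_R$ contains many disjoint balls of volume $2v_\gamma$. One of them, say $B'$, satisfies $|B'\setminus E|\le\delta$.

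Take a continuous increasing family of balls $B$ that starts at a point, passes through $B'$ and ends at $B_R$. By (2.2) and (5.1),
$$\mathcal F_g(E\cup B)-\mathcal F_g(E)\le F_\gamma(|B|)-F_\gamma(|E\cap B|).$$
If $B\subset B'$, the right side is at most $\eta$. If $B\supset B'$, then $|B|\ge|E\cap B|\ge v_\gamma$, so the right side is nonpositive.

We have now reached $E'=E\cup B_R$. Continue with $E'\cap B_r$, decreasing $r$ to $R$. By (K1), $\operatorname{Per}(E'\cup B_r)\ge\operatorname{Per}(B_r)$. Hence (2.2) gives $\operatorname{Per}(E'\cap B_r)\le\operatorname{Per}(E')$. Since $g<0$ outside $B_R$, we get $\mathcal F_g(E'\cap B_r)\le\mathcal F_g(E')$. ∎

From now on $R$ is as in Lemma 5.1.

### 5.2 Relaxation in the stable phase

We use canonical paths [19, 21]. For a set $V$ of configurations, let $f_V$ be the average of $f$ under $\mu(\cdot\mid V)$.

**Lemma 5.2.** *(a) There is $\delta_0>0$ with the following property, for small $h$. If $S\subset\Lambda$ and $|S|\le\delta_0N^d$, then the heat bath in $S$, with any frozen exterior, has spectral gap at least $e^{-\eta a/2}$.*

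*(b) Every $u$ with $I(u)<\infty$ has an open neighbourhood $V$ such that, for small $h$ and all $f$,*
$$\sum_{\sigma\in V}\mu(\sigma)(f(\sigma)-f_V)^2\le e^{\eta a}\mathcal E(f),\qquad\mu(V)\le e^{-(I(u)-\eta)a}.$$

*Proof.* Join $\sigma$ to $\sigma'$ by replacing spins in lexicographic order. An initial segment $A$ of this order is a union of at most $d$ lattice boxes, so Lemma 4.1 applies uniformly in $A$.

Let $\xi$ equal $\sigma'$ on $A$ and $\sigma$ elsewhere, and let $\hat\xi$ be the opposite mixture. For fixed $A$, the map $(\sigma,\sigma')\mapsto(\xi,\hat\xi)$ is injective, and
$$\mu(\sigma)\mu(\sigma')=\mu(\xi)\mu(\hat\xi)\exp\Big\{\beta\sum_{x\in A,\,y\notin A}J(x-y)(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)\Big\}.\tag{5.2}$$
Suppose that, for all $\sigma,\sigma'\in V$ and all $A$, the exponent is at most $W$ and $\hat\xi$ lies in a set $\hat V$. The Cauchy–Schwarz inequality along the paths gives
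$$\sum_{\sigma,\sigma'\in V}\mu(\sigma)\mu(\sigma')(f(\sigma)-f(\sigma'))^2\le C|\Lambda|\,e^{W}\mu(\hat V)\,\mathcal E(f).\tag{5.3}$$

For (a), apply this argument to the conditional measure in $S$, with $V$ the whole configuration space. Separate the pairs at distance at most $rN$ from the others. Lemma 4.1(a) gives $W\le Ca(r^{1-s}+r^{-s}\delta_0)$. Choose $r$ small, and then $\delta_0$.

For (b), let $V$ be the $\|\cdot\|_*$-ball of radius $r$ about $u$. We may take $\hat V$ to be the closed ball of radius $Cr$. For small $r$, Lemma 4.1 gives $W\le\eta a/3$. Theorem 3.1 and lower semicontinuity give $\mu(\hat V)\le e^{\eta a/3}\mu(V)$ and the stated bound on $\mu(V)$. Divide (5.3) by $2\mu(V)$. ∎

**Proposition 5.3.** *For small $h$, every $t\ge e^{5\eta a}$ and every probability measure $\nu\le Y\mu$,*
$$\|\nu P_t-\mu\|_{\rm TV}\le3\sqrt Y\,e^{-\Gamma a}.$$

*Proof.* We prove a weak Poincaré inequality in the sense of [26]. Cover the compact set $\{I\le2\Gamma\}$ by finitely many of the neighbourhoods $V(u)$ of Lemma 5.2(b), with $I(u)\le2\Gamma$. By Theorem 3.1, the complement of their union has measure at most $e^{-2\Gamma a}$.

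Fix one of the centres $u$, and cover its path from Lemma 5.1 by such neighbourhoods. We obtain a finite chain $V_0=V(u),V_1,\dots,V_n=V(u_{B_R})$ in which consecutive members share a point of the path. Hence
$$\mu(V_i\cap V_{i+1})\ge e^{-(I(u)+\eta+o(1))a}.$$
Lemma 5.2(b) also gives
$$\mu(V_i\cap V_{i+1})\,(f_{V_i}-f_{V_{i+1}})^2\le4e^{\eta a}\mathcal E(f).$$
Since $\mu(V_0)\le e^{-(I(u)-\eta)a}$, it follows that
$$\mu(V_0)(f_{V_0}-f_{V_n})^2\le e^{(3\eta+o(1))a}\mathcal E(f).$$
Summing over the cover, we obtain, for $|f|\le1$,
$$\operatorname{Var}_\mu f\le e^{4\eta a}\mathcal E(f)+4e^{-2\Gamma a}.$$
Apply this to $P_tf$, whose variance has time derivative $-2\mathcal E(P_tf)$. For $t\ge e^{5\eta a}$ we get $\operatorname{Var}_\mu P_tf\le5e^{-2\Gamma a}$. Finally, $|\nu P_tf-\mu f|^2\le Y\operatorname{Var}_\mu P_tf$ by Cauchy–Schwarz. ∎

### 5.3 Nucleation along the reference path

**Proposition 5.4.** *Let $T=e^{2\eta a}$ and $p=e^{-(\Gamma_\gamma+\eta)a}$. For small $h$ there is a probability measure $\nu\le2\mu$ such that $P_T(\boxminus,\cdot)$ stochastically dominates $p\nu+(1-p)\delta_\boxminus$.*

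*Proof.* Put $T_1=e^{\eta a}$. Every configuration has Gibbs probability at least $e^{-C|\Lambda|}$. Hence a heat bath with gap at least $e^{-\eta a/2}$ has, at time $T_1$, a law that is pointwise at least half its invariant law.

**Step 1: the minus phase.** Partition $\Lambda$ into cubes of side $\lceil\log N\rceil$, truncated at the boundary. Let $\nu_0$ be the product of their Gibbs measures, each with minus boundary conditions and field $h\theta$. Our process dominates the product of the corresponding dynamics. By Lemma 5.2(a), the law of that product at time $T_1$ is at least $\nu_0/2$.

Under $\nu_0$ the profile converges to $u_\varnothing$ in probability. Indeed, the cubes are independent, their sides diverge, and $h(\log N)^d\to0$. Moreover
$$\frac{\nu_0(\sigma)}{\mu(\sigma)}\propto\exp\Big\{-\beta\sum J(x-y)(1+\sigma_x)(1+\sigma_y)\Big\},$$
where the sum runs over pairs in different cubes. This ratio is decreasing, so (K4) applies to $\nu_0$.

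**Step 2: the schedule.** Choose radii $0=r_0<r_1<\dots<r_n$ with $D\subset B_{r_n}$. We require that they include $R$ and the radius of volume $v_\gamma$, and that each shell $S_i=D\cap(B_{r_i}\setminus B_{r_{i-1}})$ has volume less than $\delta_0/2$.

Update only $S_1$ for time $T_1$, then only $S_2$ for time $T_1$, and so on. Suppress all remaining updates up to time $T$. By Lemma 5.2(a), the resulting kernel is at least $2^{-n}\Pi$, where $\Pi$ resamples the shells in order from their exact conditional laws.

Put $E_i=B_{\min(r_i,R)}$ and
$$\Delta_i=\mathcal F_g(E_i)-\inf\{\mathcal F_g(E):E\triangle E_i\subset S_i\}.$$
For $r_i\le R$, the competitors satisfy $E_{i-1}\subset E\subset E_i$. By (5.1) and concavity,
$$\Delta_i\le\big(F_\gamma(|E_i|)-F_\gamma(|E_{i-1}|)\big)_+.$$
For $r_i>R$ we have $\Delta_i=0$, since $B_R$ is the minimizer. Thus
$$\sum_i\Delta_i\le\Gamma_\gamma.\tag{5.4}$$

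**Step 3: a lower bound on $\Pi$.** Fix a small $\delta>0$. Let $A_i^-$ be the event that the profile of the spins in $S_i$ is within $\delta$ of $u_\varnothing\mathbb 1_{S_i}$ in the norm $\|\cdot\|_*$. Define $A_i^+$ in the same way with $u_{B_R}\mathbb 1_{S_i}$. Put
$$U^\pm=\bigcap_iA_i^\pm,\qquad O_i=\bigcap_{j<i}A_j^+\cap\bigcap_{j>i}A_j^-.$$
We write $\asymp$ for equality up to a factor $e^{\pm\epsilon a}$, where $\epsilon\to0$ as $h\to0$ and then $\delta\to0$.

Factor $\mu(\sigma)=Z^{-1}e^{\Phi(\sigma)}\prod_i\pi_i(\sigma_{S_i})$, where $\Phi$ contains the interactions between different shells. By Lemma 4.1, $\Phi/a$ is a continuous function of the profile, up to a uniform $o(1)$.

Let $\xi\in U^-$ and $\sigma\in U^+$. Let $\xi^i$ equal $\sigma$ on the first $i$ shells and $\xi$ on the others. Then
$$\Pi(\xi,\sigma)=\prod_i\frac{\pi_i(\sigma_{S_i})e^{\Phi(\xi^i)}}{Z_i(\xi^i)},$$
where $Z_i(\xi^i)$ is the sum of $\pi_ie^\Phi$ over the spins in $S_i$. Each of $e^{\Phi(\xi^i)}$, $Z_i(\xi^i)$ and $e^{\Phi(\sigma)}$ is constant up to $\asymp$ on $U^-\times U^+$. Since $\mu(U^+)\to1$, it follows that
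$$\Pi(\xi,\sigma)\asymp\Pi(\xi,U^+)\,\mu(\sigma).$$

For the same reason, the conditional probability of $A_i^+$ given any exterior configuration in $O_i$ is $\asymp\mu(A_i^+\mid O_i)$. The event $A_i^+\cap O_i$ contains a neighbourhood of $u_{E_i}$. As $\delta\to0$, the closure of $O_i$ shrinks to the set of profiles that agree with $u_{E_i}$ outside $S_i$. Theorem 3.1 and lower semicontinuity therefore give
$$\mu(A_i^+\mid O_i)\ge e^{-(\Delta_i+\epsilon)a}.$$
Multiply these bounds and use (5.4). For small $\delta$ we obtain
$$\Pi(\xi,\sigma)\ge e^{-(\Gamma_\gamma+\eta/2)a}\mu(\sigma),\qquad\xi\in U^-,\ \sigma\in U^+.$$

Since $\nu_0(U^-)\to1$, monotonicity and (K4) prove the proposition with $\nu=\mu(\cdot\mid U^+)$. ∎

## 6 The bottleneck in a large volume

An exponentially large region contains many subcritical droplets, so the critical volume must be imposed locally. We do this with a penalty that vanishes until some window contains a critical amount of the plus phase. In this section $C$ does not depend on $w$ or $\rho$.

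### 6.1 A localized isoperimetric inequality

Let $W=[0,w)^d$ and $A_0=2\beta m+\Gamma/v_c$. Define
$$\Psi(E)=A_0w^{-d}\int_{\mathbb R^d}\big(|E\cap(W+z)|-v_c\big)_+\,dz.$$

**Lemma 6.1.** *Every bounded measurable set $E$ satisfies*
$$\mathcal F(E)+\Psi(E)\ge(\Gamma/v_c-Cw^{-s})|E|.$$

*Proof.* By concavity, $F(v)\ge\Gamma v/v_c$ for $v\le v_c$. For larger $v$ we have $F(v)\ge\Gamma-2\beta m(v-v_c)$. Hence, for all $v\ge0$,
$$F(v)+A_0(v-v_c)_+\ge\Gamma v/v_c.$$
Tile space by translates $Q$ of $W$, with a uniformly random shift. Apply this inequality and (K1) to each set $E\cap Q$, sum over $Q$, and average over the shift. The penalties average to $\Psi(E)$. Moreover,
$$\sum_Q\operatorname{Per}(E\cap Q)-\operatorname{Per}(E)=\sum_{Q\ne Q'}\mathcal K(E\cap Q,E\cap Q').$$
The mean of the right side is at most $|E|\int k(z)\min\{1,\sqrt d|z|/w\}\,dz\le Cw^{-s}|E|$. ∎

### 6.2 Probability of a critical window

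Given $\rho$, define the truncated couplings and the compensated field by
$$\bar J(x)=J(x)\mathbb 1_{\{|x|_\infty\le3\rho N\}},\qquad\bar h=h+\sum_x(J-\bar J)(x).$$
The corresponding *truncated dynamics* treats distant spins as pluses, so it dominates the original one.

Let $\bar H$ be its Hamiltonian on a discrete torus $\mathbb T$ of side at least $10\rho N$. With $W_N=NW\cap\mathbb Z^d$, put
$$v_z(\sigma)=N^{-d}\sum_{x\in W_N+z}\frac{\sigma_x+m}{2m},$$
$$\tilde\mu(\sigma)\propto\exp\Big\{-\beta\bar H(\sigma)-\frac{aA_0}{|W_N|}\sum_{z\in\mathbb T}(v_z(\sigma)-v_c)_+\Big\}.$$

**Proposition 6.2.** *For each $\eta>0$ and every sufficiently large $w$, there is $\rho$ such that, for small $h$ and uniformly in $\mathbb T$,*
$$\tilde\mu(v_0\ge v_c-1/w)\le e^{-(\Gamma-\eta)a}.$$

*Proof.* Let $n\ge1$ be large, to be chosen after $w$, and put $\rho=(\sqrt d+n+2)w$. We prove the bound conditionally on any configuration outside $\Lambda=ND\cap\mathbb Z^d$. It suffices to consider an arbitrary sequence of such exterior configurations, with $h\to0$, and to pass to subsequences.

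**Step 1: the conditional rate function.** The couplings inside $\Lambda$ are not truncated. The conditional field satisfies $|b_x-h|\le\sum_{y\notin\Lambda}J(x-y)$.

The rescaled fields $N^sb$ are precompact in $L^1(D)$. Indeed, away from $\partial D$ they are, up to a convergent constant, convolutions of bounded functions with kernels that converge in $L^1$. Near $\partial D$ they are dominated by an integrable function. The penalty terms that depend on the spins in $\Lambda$ form a uniformly bounded, equicontinuous family of functions of the profile.

Along a subsequence, Corollary 4.5 therefore applies. The rate at $u_E$ is $\mathcal G(E)-\min\mathcal G$, where
$$\mathcal G(E)=2\beta m^2\operatorname{Per}_D(E)-2\beta m\int_Eb+\Psi'(E),\qquad b\le1+k_D.$$
The functional $\Psi'$ is the contribution to $\Psi$ of the windows contained in $D$, plus a term depending only on the part of $E$ within sup-distance $w$ of $\partial D$.

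It remains to prove that $\mathcal G(E)-\min\mathcal G\ge\Gamma-\eta/2$ whenever $|E\cap W|\ge v_c-2/w$.

**Step 2: removing a ball.** For $r\le(\sqrt d+n)w$, put $E_r=E\cap B_r$. We have
$$\operatorname{Per}_D(E)-\operatorname{Per}_D(E\setminus B_r)=\operatorname{Per}(E_r)-\int_{E_r}k_D-2\mathcal K(E_r,E\setminus B_r).$$
The function $v\mapsto(v-v_c)_+$ is superadditive on $[0,\infty)$, so $\Psi'(E)-\Psi'(E\setminus B_r)\ge\Psi(E_r)$. Also, $k_D\le Cw^{-s}$ on $B_r$. Lemma 6.1 now gives
$$\mathcal G(E)-\min\mathcal G\ge(\Gamma/v_c-Cw^{-s})|E_r|-C\mathcal K(E_r,\mathbb R^d\setminus B_r).\tag{6.1}$$

**Step 3: averaging over the radius.** Let $X$ be a standard exponential variable. Take $r=(\sqrt d+X)w$ if $X\le n$, and $r=0$ otherwise. Then
$$\chi(x):=\mathbb P(x\in B_r)=\big(e^{-(|x|/w-\sqrt d)_+}-e^{-n}\big)_+.$$
For $x$ in the support of $\chi$,
$$\mathbb P(x\in B_r,\ y\notin B_r)\le(\chi(x)+e^{-n})\min\{1,|x-y|/w\}.$$
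Averaging (6.1), we get
$$\mathcal G(E)-\min\mathcal G\ge(\Gamma/v_c-Cw^{-s})\int_E\chi-Ce^{-n}(nw)^d.$$
Since $\chi=1-e^{-n}$ on $W$, we have $\int_E\chi\ge(1-e^{-n})(v_c-2/w)$. Choose $w$ large, and then $n$ large. ∎

## 7 Relaxation time and gate: proof of the main results

### 7.1 Relaxation time

*Proof of Theorem 3.3.* We first reduce to single spins. In a fixed box, $\sigma^L_t$ dominates the zero-field process with minus boundary conditions, and is dominated by the field-$h$ process with plus boundary conditions. As $h\to0$ and then the box grows, the laws of these two processes at time $t$ converge to $\mu^-$ and $\mu^+$.

Two ordered spins disagree with probability equal to half the difference of their means. It therefore suffices to show, for each fixed site $x$, that
$$\limsup\mathbb E\sigma_t^L(x)\le-m\ \text{ in case (a)},\qquad\liminf\mathbb E\sigma_t^L(x)\ge m\ \text{ in case (b)}.$$

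**Proof of (a).** The hypothesis is equivalent to $\lambda+d\min\{\ell,\lambda\}<\Gamma$. Choose $\eta$ smaller than the difference of the two sides. Take $w$ and $\rho$ from Proposition 6.2, and put $L_1=\min\{L,\lceil N^{d+2}t\rceil\}$.

The truncated dynamics in $\Lambda_L$ and in $\Lambda_{L_1}$, both with minus boundary conditions, agree at $(x,t)$ with probability $1-o(1)$. Indeed, if $L_1<L$, a disagreement requires a chronological chain of $j\ge cN^{d+1}t$ rings ending at $x$, with consecutive sites within range of each other. Such a chain has probability at most $(CN^dt)^j/j!\to0$, where $C$ may depend on $\rho$.

The process in $\Lambda_{L_1}$ is dominated by the truncated dynamics on the torus $\mathbb T$ of side $4L_1$, which we start from $\tilde\mu$. Couple the latter with the stationary heat bath for $\tilde\mu$. Their update rules coincide as long as every $v_z$ is below $v_c-1/w$.

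Apply (2.1) to each window and use Proposition 6.2. The probability that the two processes separate by time $t$ is at most
$$|\mathbb T|\,(1+|W_N|t)\,e^{-(\Gamma-\eta)a}=e^{(d\min\{\ell,\lambda\}+\lambda-\Gamma+\eta+o(1))a}\to0.$$
Since $\tilde\mu$ is translation invariant and $v_0\le v_c$ with probability $1-o(1)$,
$$\mathbb E\sigma^L_t(x)\le\tilde\mu(\sigma_0)+o(1)\le-m+2mv_cw^{-d}+o(1).$$
Let $w\to\infty$.

**Proof of (b).** Put $\ell'=\min\{\ell,\Gamma/(d+1)\}$, so that $\kappa(\ell)=\Gamma-d\ell'\ge\ell'$. Choose $\gamma$ and $\eta$ such that
$$\lambda>\Gamma_\gamma-d\ell'+6\eta.$$
Use the cube $\Lambda$ and the measure $\mu$ of Section 5, and write $\mu_z$ for the translate of $\mu$ to $\Lambda+z$. Choose $L'\le L$ with $L'/N\to\infty$ and $a^{-1}\log L'\to\ell'$.

*Nucleation.* The box $\Lambda_{L'}$ contains $e^{(d\ell'+o(1))a}$ disjoint translates of $\Lambda$. Divide $[0,t/2]$ into slots of length $T=e^{2\eta a}$. In each translate and each slot, run the dynamics of Section 5 from $\boxminus$. These trials are independent, and they lie below $\sigma^L$.

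By Proposition 5.4 and Strassen's theorem, we can use independent auxiliary randomness to declare each trial successful with probability $p$. We can do this so that, given success, the trial ends above a configuration whose law is the translate of $\nu$. The expected number of successes is
$$e^{(d\ell'+\lambda-\Gamma_\gamma-3\eta+o(1))a}\to\infty.$$
So some trial succeeds with probability $1-o(1)$. Select the earliest one, breaking ties by a fixed order. Given this choice, we have a configuration below $\sigma^L$ whose law is at most $2\mu_z$. It is independent of the future clocks and marks.

*Transport.* Let $e$ be a unit lattice vector. Given a configuration on $\Lambda+z$ with law at most $2\mu_z$, restrict it to $\Lambda+z+e$ and fill the new layer with minuses.

The resulting law is at most $e^{CN^{d-1}}\mu_{z+e}$. Indeed, only $O(N^{d-1})$ sites are added or removed, and each has bounded total coupling. Shifting the piecewise smooth field $h\theta$ changes the energy by $O(N^{d-1})$ as well.

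Now run the dynamics of Section 5 in the new cube for time $e^{5\eta a}$. The configuration stays below $\sigma^L$. Since $N^{d-1}=o(a)$, Proposition 5.3 shows that its law is within $e^{-(\Gamma-o(1))a}$ of $\mu_{z+e}$ in total variation.

The profile under $\mu$ converges to $u_{B_R}$, so some site $y\in NB_R$ has $\mu(\sigma_y)\ge m-o(1)$. At most $CL'$ moves, all inside $\Lambda_{L'}$, bring the cube to $\Lambda+x-y$. They take total time $e^{(\ell'+5\eta+o(1))a}<t/2$. Their total variation errors sum to at most $e^{(\ell'-\Gamma+o(1))a}\to0$. Continue the dynamics in the final cube until time $t$. We conclude that
$$\mathbb E\sigma^L_t(x)\ge\mu(\sigma_y)-o(1)\ge m-o(1).\qquad∎$$

### 7.2 Gate

*Proof of Theorem 3.4.* Let $\mu$ now be the Gibbs measure of Theorem 3.1 with $\theta=1$. Then $\mathcal F_g\ge\mathcal F$ and $\mathcal F_g(\varnothing)=0$. The set $\{v<v_c\}$ contains a neighbourhood of $u_\varnothing$.

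One flip changes $v$ by $N^{-d}/m$. Hence $\sigma_\tau$ belongs to
$$\mathcal C=\{v_c\le v\le v_c+N^{-d}/m\}.$$
Let $\mathcal C_\varepsilon\subset\mathcal C$ be the set of configurations that violate (b).

We have $\|u_E-u_{B\cap D}\|_*\le2m|E\triangle B|$ for $E\subset D$. By (K1) and Theorem 3.1, there is $c_\varepsilon>0$, independent of $\rho$, such that
$$\frac{\mu(\mathcal C)}{\mu(v<v_c)}\le e^{-(\Gamma-o(1))a},\qquad\frac{\mu(\mathcal C_\varepsilon)}{\mu(v<v_c)}\le e^{-(\Gamma+c_\varepsilon-o(1))a}.\tag{7.1}$$
The initial law is at most $\mu/\mu(v<v_c)$. So (2.1) and the first bound in (7.1) give the lower bound in (a).

Put $\varepsilon'=\min\{\varepsilon,c_\varepsilon\}/2$, and choose $\gamma,\eta$ with $\Gamma_\gamma+4\eta<\Gamma+\varepsilon'$. For all large $\rho$, Proposition 5.4 applies in $D$. Under its measure $\nu$, the variable $v$ converges in probability to $|B_R|>v_c$.

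By monotonicity, from any configuration the process reaches $\{v\ge v_c\}$ within time $e^{2\eta a}$ with probability at least $p/2$. Repeating these attempts gives $\tau<e^{(\Gamma+\varepsilon')a}$ with probability $1-o(1)$. This completes (a).

By (2.1) and the second bound in (7.1), the process visits $\mathcal C_\varepsilon$ before time $e^{(\Gamma+\varepsilon')a}$ with probability $o(1)$. This proves (b). ∎
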